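\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}
\def\n{\noindent}
\def\L{{\bf L}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\A{{\mathcal A}}
\def\C{{\mathcal C}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\v{\vskip 1em}
\def\endproof{\hfill$\square$\goodbreak}
\def\bel{\begin{equation}\label}
\def\eeq{\end{equation}}

\begin{document}
\title{\bf Sharp Uniqueness of Weak Solutions to the One-Dimensional Vlasov-Poisson System via Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Vlasov-Poisson system in one space dimension, every nonnegative initial density $f_0\in\L^1\cap\L^2$ is shown to generate exactly one global weak solution, even within the class of nonnegative measures. No velocity moment and no bound on the spatial density is needed. The proof rests on an estimate for the flux of $f^2$ across a characteristic. The exponent $2$ cannot be lowered: in the plasma case, for every $p<2$ there is a compactly supported $f_0\in\L^p$ with two distinct solutions.
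\end{abstract}

\section{Introduction}

In one space dimension, the Vlasov-Poisson system for a particle density $f=f(t,x,v)\geq 0$ reads
\bel{vp} f_t+vf_x+Ef_v~=~0,\qquad\quad E~=~\sigma\,K*\rho,\qquad\quad \rho~=~\int f\,dv,\eeq
\bel{id} f(0,x,v)~=~f_0(x,v).\eeq
Here $v\in\R$ and $x\in\Omega$, where $\Omega$ is the line $\R$ or the circle $\T=\R/\mathbb Z$. On the line, $K(x)=\frac12\,{\rm sign}\,x$. On the circle, $K$ is the periodic function equal to $\frac12-x$ on $]0,1[\,$, which accounts for a uniform background. In both cases $K(0)=0$. The sign is $\sigma=1$ for a plasma and $\sigma=-1$ for gravitating matter.

Global smooth solutions go back to \cite{Io}. Global weak solutions with measures as initial data were constructed in \cite{ZM}, and examples in \cite{MMZ} show that they need not be unique if $f_0$ is a singular measure. When $f_0$ is a function, the available uniqueness theorems rely on a bound for $\rho$. In \cite{Bo} this comes from the assumption $f_0\leq g(|v|)$, with $g$ bounded, nonincreasing and integrable. In \cite{Ha}, a solution with $\rho\in\L^1([0,T];\L^\infty)$ is proved to be unique and stable among measure solutions. In several dimensions, the criterion of \cite{Lo} requires that $\rho$ be bounded, and its extensions \cite{Mi,CISS} require that $\rho$ lie in every $\L^q$, with slowly growing norms. The theory of rough vector fields \cite{Bou,ACF} provides a flow for a given $E$, but does not compare two solutions with different fields.

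The quantities conserved by (\ref{vp}), on the other hand, are the Lebesgue norms of $f$, and these give no bound on $\rho$ beyond $\L^1$. One is thus led to ask for which $p$ the condition $f_0\in\L^1\cap\L^p$ implies uniqueness. To our knowledge this has remained open for every $p$, including $p=\infty$ with finite energy. We prove that $p=2$ is sufficient, and that for a plasma no smaller exponent is.

The obstacle lies in the equation of characteristics
\bel{car}\ddot x(t)~=~E(t,x(t)).\eeq
Since $E_x$ is merely integrable, (\ref{car}) might have several solutions with the same initial data. For the Camassa-Holm equation, Bressan, Chen and Zhang \cite{BCZ} removed a similar obstacle by integrating the balance law for the quadratic density $u_x^2$ up to a characteristic, and by replacing $x$ with the variable $\beta=x+\int_{-\infty}^xu_x^2$. Two steps of our proof resemble these devices, in a kinetic setting where characteristics cross one another.
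\begin{itemize}
\item Our quadratic density is $f^2$. For a smooth solution on the line one has
\bel{flux}\frac d{dt}\int_{-\infty}^{x(t)}\!\!\int f^2\,dv\,dx~=~\int(\dot x(t)-v)\,f^2(t,x(t),v)\,dv.\eeq
If no particle crosses the curve $x(\cdot)$ more than $N$ times, the unsigned flux $\iint|v-\dot x|f^2\,dv\,dt$ is at most $N\|f_0\|_{\L^2}^2$. By the Cauchy-Schwarz inequality this controls $\int\rho(t,x(t))\,dt$, up to the logarithmic divergence of $\int dv/|v-\dot x|$.
\item To count the crossings we use an adapted variable on the time axis,
\bel{beta}\beta(t)~=~\lambda t+\lambda^{-1}\int^t q(s)\,ds,\eeq
where $q$ is a sum of averages of $\rho$ around $x(t)$. While $\beta$ increases by one unit, a particle can cross essentially only once. Hence $N$ is bounded by the square root of the same kind of quantity that we wish to estimate, and the argument closes.
\end{itemize}
As a result, the field becomes log-Lipschitz once it is integrated in time along a characteristic.

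Some ingredients are borrowed. That transversal crossing can restore uniqueness for an ODE is the theme of \cite{Br}. Averaging the force along trajectories, with particles sorted by relative velocity, goes back to \cite{Pf}, and was combined with a uniform distance between trajectories in \cite{HJ}. The logarithmic weight on velocities used in Lemma~3 appears in \cite{LP,Ia}. Our counterexample consists of infinitely many events accumulating at $t=0$, as do classical examples in impact dynamics \cite{Sc}.

Section~2 contains the definitions and the two main results, Theorems~2 and~3. The estimate along a characteristic (Lemma~2) and a comparison principle are derived in Section~3. Uniqueness is proved in Section~4 and the counterexample is built in Section~5. Section~6 treats plane symmetric solutions in higher dimensions.

\section{Basic definitions and results}

Let $Z=\Omega\times\R$ be the phase space. We write $\|x\|$ for the distance from $x$ to $0$ in $\Omega$, and $|a-a'|=\|x-x'\|+|v-v'|$ for points $a=(x,v)$, $a'=(x',v')$ of $Z$. Curves on $\T$ are always lifted to $\R$.
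\v
\n{\bf Definition 1.} {\it A weak solution of (\ref{vp})-(\ref{id}) is a weakly continuous family $\{f(t)\,;~t\geq0\}$ of nonnegative measures on $Z$, with constant finite mass $M$, such that
\bel{weak}\int_0^\infty\!\!\int\big[\vp_t+v\vp_x+E\vp_v\big]\,df(t)\,dt+\int\vp(0,\cdot)\,df_0~=~0\eeq
for all $\vp\in\C^1_c(\R\times Z)$, where $E(t,x)\doteq\sigma\int K(x-y)\,df(t)(y,w)$.}
\v
The field $E$ is a Borel function, defined at every point, with $|E|\leq M/2$. For two measures of equal mass, let $d(\mu,\mu')$ be the infimum of all $\delta>0$ for which some measure $\pi$ on $Z\times Z$, with marginals $\mu$ and $\mu'$, satisfies $\pi\{|a-a'|>\delta\}\leq\delta$. By Strassen's theorem this is the Prokhorov distance, which metrizes weak convergence.

We shall use the superposition principle \cite[Theorem 3.4]{AC} in the following form. It applies because the vector field $(v,E)$ has linear growth; for $\Omega=\T$ one embeds the cylinder $Z$ in $\R^3$.
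\v
\n{\bf Theorem 1.} {\it Let $E$ be a bounded Borel function and let $f(t)$ be a weakly continuous family of finite nonnegative measures satisfying (\ref{weak}). For every $T>0$ there is a measure $\Pi$, concentrated on the solutions $Y\in W^{2,\infty}([0,T])$ of (\ref{car}), whose image under $Y\mapsto(Y(t),\dot Y(t))$ is $f(t)$, for all $t\in[0,T]$.}
\v
Our first result holds for both domains and both signs.
\v
\n{\bf Theorem 2.} {\it Let $0\leq f_0\in\L^1(Z)\cap\L^2(Z)$. Then (\ref{vp})-(\ref{id}) has exactly one weak solution $f$. Moreover:
\begin{itemize}
\item[(i)] The equation (\ref{car}) has a unique solution for every initial point in $Z$. Its flow $\Phi_t$ is an area preserving homeomorphism of $Z$, and $f(t)=f_0\circ\Phi_t^{-1}$.
\item[(ii)] If $g$ is any weak solution with the same mass, and $d(f_0,g(0))<\delta\leq1/4$, then
\bel{stab}d\big(f(t),g(t)\big)~\leq~\omega(t,\delta)~\doteq~\delta\,\exp\Big\{C(1+t)\sqrt{|\ln\delta|}\Big\}\qquad\hbox{for all }t\geq0,\eeq
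where $C$ depends only on $\|f_0\|_{\L^1}$ and $\|f_0\|_{\L^2}$.
\end{itemize}}

The empirical measure of any solution to the particle system $\ddot x_i=\frac{\sigma M}n\sum_{j=1}^nK(x_i-x_j)$ is a weak solution. Hence (\ref{stab}) extends the mean field limit of \cite{Ha} to all data in $\L^1\cap\L^2$.
\v
\n{\bf Theorem 3.} {\it Let $\sigma=1$, let $\Omega=\R$ or $\T$, and let $1<p<2$. There is a compactly supported $0\leq f_0\in\L^p(Z)$ for which (\ref{vp})-(\ref{id}) has two distinct weak solutions, both satisfying $\|f(t)\|_{\L^p}\leq\|f_0\|_{\L^p}$ for all $t\geq0$. Each is a weak limit of solutions whose initial data are bounded and converge to $f_0$ in $\L^p$.}
\v
Finally, consider the plasma system on $\T^D\times\R^D$,
\bel{vpd}f_t+v\cdot\nabla_xf-\nabla\phi\cdot\nabla_vf~=~0,\qquad\qquad-\Delta\phi~=~\rho-\int\rho\,dx.\eeq
A solution is {\it plane symmetric} if it does not depend on $x_2,\ldots,x_D$. Such solutions are understood as in Definition~1, with $v'=(v_2,\ldots,v_D)$ as an additional variable. For $D=3$, the exponent $p=2$ corresponds exactly to finite energy.
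\v
\n{\bf Corollary 1.} {\it
\begin{itemize}
\item[(i)] Let $D=3$. If $0\leq f_0\in\L^1\cap\L^\infty$ is plane symmetric and $|v|^2f_0\in\L^1$, then (\ref{vpd}) has exactly one plane symmetric weak solution with initial data $f_0$.
\item[(ii)] Let $D\geq2$ and $0<s<D-1$. Then (\ref{vpd}) has two distinct plane symmetric weak solutions with the same initial data, such that $0\leq f\leq1$ and $(1+|v|^s)f\in\L^\infty_{loc}([0,\infty[\,;\L^1)$.
\end{itemize}}

In particular, bounded solutions with finite energy are not unique when $D\geq4$. We do not settle the gravitational case with $p<2$, nor the three-dimensional finite energy problem without symmetry.

\section{Preliminary lemmas}

In this section and the next, $f_0$ is as in Theorem~2, $M=\|f_0\|_{\L^1}>0$, and $C$ denotes constants depending only on $M$ and $\|f_0\|_{\L^2}$. We fix $0<\delta\leq1/4$ and set $L\doteq|\ln\delta|>1$.

For $0<\nu\leq\delta$, let $K_\nu(x)$ be the average of $K$ over $[x-\nu,x+\nu]$, and set $K_0=K$. Then $|K_\nu|\leq1/2$, and $K_\nu(x)=K(x)$ if $\|x\|>\nu$. For all $\nu,\nu'\in[0,\delta]$ and $x,x'\in\R$ we have
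\bel{ker}\big|K_\nu(x)-K_{\nu'}(x')\big|~\leq~|x-x'|+{\bf 1}_{\{\|x\|\leq|x-x'|+\delta\}}.\eeq
Indeed, if the last term vanishes, both kernels agree with $K$ between $x$ and $x'$, where $K$ is affine with slope $0$ or $-1$.

For $\nu>0$ the kernel $K_\nu$ is bounded and Lipschitz continuous. By Picard iteration, the problem
\bel{reg}\ddot X^\nu(t,a)~=~\sigma\int K_\nu\big(X^\nu(t,a)-X^\nu(t,a')\big)f_0(a')\,da',\qquad(X^\nu,\dot X^\nu)(0,a)=a,\eeq
has a unique global solution. The map $\Phi^\nu_t=(X^\nu,\dot X^\nu)(t,\cdot)$ is the flow of a Lipschitz, divergence free vector field. It is therefore an area preserving homeomorphism, and $f^\nu(t)\doteq f_0\circ(\Phi^\nu_t)^{-1}$ has the same Lebesgue norms as $f_0$.

The first lemma, a variant of Lyapunov's inequality, bounds the distance that a particle can travel inside a strip.
\v
\n{\bf Lemma 1.} {\it Let $J$ be a compact interval of length $h$, let $q>0$ be integrable and set $Q=\int_Jq\,dt$. If $r>0$ and $z\in W^{2,1}(J)$ satisfies $|\ddot z|\leq q\cdot\max\{|z|,r\}$, then
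\bel{var}\int_{J\cap\{|z|\leq r\}}|\dot z|\,dt~\leq~3r\big(1+2\sqrt{hQ}\big).\eeq}

\n{\bf Proof.} Define $\beta$ by (\ref{beta}) with $\lambda=\sqrt{Q/h}$. Its increment over $J$ is $2\sqrt{hQ}$. We can thus divide $J$ into at most $1+2\sqrt{hQ}$ closed intervals $I$, on each of which $\beta$ increases by at most $1$. By the inequality between arithmetic and geometric means, $|I|\int_Iq\,dt\leq1/4$.

Let $t_1<t_2$ be the first and last times in $I$ at which $|z|\leq r$. If there are no two such times, $I$ does not contribute to (\ref{var}). Call $\ell=\int_{t_1}^{t_2}|\dot z|\,dt$. On $[t_1,t_2]$ we have $|z|\leq r+\ell$, and at some point $|\dot z|\leq2r/(t_2-t_1)$. Therefore
$$\ell~\leq~2r+|I|\int_{t_1}^{t_2}|\ddot z|\,dt~\leq~2r+\frac{r+\ell}4\,.$$
Hence $\ell\leq3r$. Summing over the intervals gives (\ref{var}).\endproof
\v
We now come to the main estimate. The mass within distance $r$ of the characteristic starting at $a$ will be denoted by
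$$S_a(t,r)~\doteq~\iint_{\|x-X^\nu(t,a)\|\leq r}f^\nu(t,x,v)\,dx\,dv.$$

\n{\bf Lemma 2.} {\it Let $0<\nu\leq\delta$. For every $a\in Z$ and every compact time interval $J$ of length $h\leq h_0\doteq\min\{1/8,\,1/M\}$, one has
\bel{strip}\int_JS_a(t,r)\,dt~\leq~C(1+hL)\,r\qquad\hbox{for all }r\geq\delta.\eeq}

\n{\bf Proof.} {\bf 1.} We need to bound the quantity
$$\Lambda~\doteq~\sup_{r\geq\delta}~\frac1r\int_JS_a(t,r)\,dt,$$
which is finite because $S_a\leq M$. For $r\geq1/4$ the ratio is at most $4Mh\leq4$. Fix $r\in[\delta,1/4]$.

For a particle $a'\in Z$, consider the relative position $z(t)=X^\nu(t,a')-X^\nu(t,a)$. Since $|\ddot z|\leq M$, the velocity $\dot z$ varies by at most $1$ on $J$. We call $a'$ {\it fast} if $W\doteq\min_J|\dot z|\geq1$, and {\it slow} otherwise.

For a fast particle, $z$ is monotone and $W\leq|\dot z|\leq2W$. It passes through the strip $\{\|z\|\leq r\}$ at most once on the line, and at most $2Wh+2$ times on the circle. Each passage takes a time $\leq2r/W$, so the total time is $\leq5r$. The fast particles thus contribute at most $5Mr$ to the integral in (\ref{strip}).
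\v
{\bf 2.} A slow particle satisfies $|\dot z|\leq2$ on $J$. If it visits the strip, we can choose the lift so that $|z|\leq r+2h\leq1/2$ on $J$, and then $\|z\|=|z|$. By (\ref{ker}),
$$|\ddot z|~\leq~M|z|+S_a(t,|z|+\delta)~\leq~q(t)\max\{|z|,r\},\qquad\quad q(t)~\doteq~M+\sum_{j\geq0,~2^j\delta\leq1}\frac{S_a(t,2^{j+2}\delta)}{2^j\delta}\,.$$
For the second inequality, take $j$ with $2^j\delta\leq\max\{|z|,r\}<2^{j+1}\delta$. The function $q$ does not depend on $a'$. The sum has at most $CL$ terms, each with integral $\leq4\Lambda$. Hence $Q\leq1+CL\Lambda$, and Lemma~1 yields
\bel{cross}\int_{J\cap\{\|z\|\leq r\}}|\dot z|\,dt~\leq~3rN,\qquad\quad N~\doteq~1+2\sqrt{hQ}~\leq~C+C\sqrt{hL\Lambda}\,.\eeq
\v
{\bf 3.} Let $\tilde f$ be the part of $f^\nu$ carried by slow particles. Write $w=v-\dot X^\nu(t,a)$, and let $\Sigma$ be the set of all $(t,x,v)$ with $t\in J$, $\|x-X^\nu(t,a)\|\leq r$ and $|w|\leq2$. The flow transports the measure $\tilde f^2\,dx\,dv$. By (\ref{cross}) we thus obtain a bound on the unsigned flux in (\ref{flux}), integrated across the strip:
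$$\iiint_\Sigma|w|\,\tilde f^2~=~\int_{\rm slow}f_0^2(a')\left(\int_{J\cap\{\|z\|\leq r\}}|\dot z|\,dt\right)da'~\leq~3rN\,\|f_0\|^2_{\L^2}.$$
In addition, $\iiint_\Sigma\tilde f^2\leq h\|f_0\|_{\L^2}^2$. The Cauchy-Schwarz inequality now gives
$$\iiint_\Sigma\tilde f~\leq~\left(\iiint_\Sigma(|w|+r)\tilde f^2\right)^{1/2}\left(2rh\int_{-2}^2\frac{dw}{|w|+r}\right)^{1/2}~\leq~Cr\sqrt{NhL}\,.$$
\v
{\bf 4.} Adding the two contributions and taking the supremum over $r$, we find
$$\Lambda~\leq~C+C\sqrt{NhL}~\leq~C(1+N+hL)~\leq~C(1+hL)+C\sqrt{hL\Lambda}\,.$$
Since $\Lambda$ is finite, this implies $\Lambda\leq C(1+hL)$.\endproof
\v
Next we compare $X^\nu$ with an arbitrary family of interacting particles. No integrability is required of their distribution in phase space.
\v
\n{\bf Lemma 3.} {\it Let $0<\nu\leq\delta$ and $0\leq\nu'\leq\delta$. Let $(\A,\pi)$ be a measure space, and let $\alpha\mapsto a_\alpha\in Z$ be a map which carries $\pi$ to $f_0\,da$. Consider a measurable family of curves $Y_\alpha\in W^{2,\infty}([0,T])$ satisfying
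$$\ddot Y_\alpha~=~\sigma\int K_{\nu'}(Y_\alpha-Y_{\alpha'})\,d\pi(\alpha'),$$
and set $\Delta_\alpha=Y_\alpha-X^\nu(\cdot,a_\alpha)$. Assume that $|\Delta_\alpha(0)|+|\dot\Delta_\alpha(0)|\leq\delta$ for all $\alpha$ in a set $\A_0$ with $\pi(\A\setminus\A_0)\leq\delta$. Then, with $\omega$ as in (\ref{stab}),
\bel{comp}|\Delta_\alpha(t)|+|\dot\Delta_\alpha(t)|~\leq~\omega(t,\delta)\qquad\hbox{for every }\alpha\in\A_0,~~t\in[0,T].\eeq}

\n{\bf Proof.} Let $h=h_1/\sqrt L$, with $h_1\leq h_0$ to be chosen. Define
$$R(t)~\doteq~\max\Big\{\delta,~\sup_{\alpha\in\A_0}~\sup_{s\leq t}\big(|\Delta_\alpha(s)|+h|\dot\Delta_\alpha(s)|\big)\Big\}.$$
Then $R(0)=\delta$, and $R$ is finite because $|\ddot\Delta_\alpha|\leq M$. Take $t<t'\leq t+h$ and set $r=R(t')$. For $\alpha\in\A_0$ and $s\leq t'$, we use (\ref{ker}) if $\alpha'\in\A_0$, and the trivial bound $1$ otherwise. This yields
$$|\ddot\Delta_\alpha(s)|~\leq~2Mr+S_{a_\alpha}(s,3r)+\delta.$$
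By Lemma~2, $\int_t^{t'}|\ddot\Delta_\alpha|\,ds\leq C(1+hL)r$. Consequently
$$R(t')~\leq~2R(t)+2Ch(1+hL)R(t')~\leq~2R(t)+2C(h_1+h_1^2)R(t').$$
Choosing $h_1$ so that $2C(h_1+h_1^2)\leq1/2$, we get $R(t')\leq4R(t)$. By induction, the left hand side of (\ref{comp}) is at most $h^{-1}4^{1+t/h}\delta\leq\omega(t,\delta)$.\endproof

\section{Proof of Theorem 2}

{\bf 1.} Observe that $\omega(t,\delta)\to0$ as $\delta\to0$. We apply Lemma~3 with $\A=\A_0=Z$, $\pi=f_0\,da$ and $Y_a=X^{\nu'}(\cdot,a)$. This gives
\bel{cau}\sup_{a\in Z}\big|\Phi_t^\nu(a)-\Phi_t^{\nu'}(a)\big|~\leq~\omega(t,\delta)\qquad\hbox{for }0<\nu,\nu'\leq\delta.\eeq
Hence, as $\nu\to0$, the flows converge to a continuous map $\Phi_t=(X,\dot X)(t,\cdot)$, uniformly on $[0,T]\times Z$ for every $T$.

Since (\ref{comp}) holds for every index, we are free to enlarge $\A_0$ by one index of measure zero. Taking $\nu'=\nu$, we see that two characteristics of (\ref{reg}) which start within distance $\delta\geq\nu$ remain within distance $\omega(t,\delta)$. The same is true backward in time, because $s\mapsto f^\nu(t-s,x,-v)$ is again a solution of the regularized system, with the same norms.

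If now $\Phi^\nu_t(a)=\Phi_t^{\nu'}(a')$, then $|\Phi^\nu_t(a)-\Phi^\nu_t(a')|\leq\omega(t,\delta)$ by (\ref{cau}). For small $\delta$ it follows that $|a-a'|\leq\omega(t,\omega(t,\delta))$. The inverse maps thus converge uniformly as well. Therefore $\Phi_t$ is a homeomorphism, and it preserves area.
\v
{\bf 2.} Set $f(t)=f_0\circ\Phi_t^{-1}$. For fixed $t$ and $a$, the set of points $a'$ with $\|X(t,a')-X(t,a)\|=0$ has zero area. By dominated convergence we can let $\nu\to0$ in (\ref{reg}). Hence every curve $X(\cdot,a)$ solves (\ref{car}), with the field generated by $f$. It follows that $f$ is a weak solution.

Let $Y$ be any solution of (\ref{car}) starting at a point $a$. Apply Lemma~3 with $\nu'=0$ to the family $\{X(\cdot,a')\}$, enlarged by the curve $Y$. Letting $\nu\leq\delta\to0$ we obtain $Y=X(\cdot,a)$. This proves (i).
\v
{\bf 3.} Let $g$ be as in (ii), and let $\Pi$ represent $g$ on $[0,T]$ as in Theorem~1. Choose a measure on $Z\times Z$ with marginals $f_0$ and $g(0)$, giving mass $\leq\delta$ to the set $\{|a-a'|>\delta\}$. Gluing it to $\Pi$ along the common marginal $g(0)$, we obtain a measure $\pi$ on pairs $\alpha=(a,Y)$ which satisfies the assumptions of Lemma~3, with $\nu'=0$.

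Letting $\nu\to0$ in (\ref{comp}), we find that $|\Phi_t(a)-(Y(t),\dot Y(t))|\leq\omega(t,\delta)$ outside a set of measure $\leq\delta$. This proves (\ref{stab}). If $g(0)=f_0$, then $\delta$ is arbitrary and $g=f$.\endproof

\section{Proof of Theorem 3}

The initial data will consist of infinitely many levels, of decreasing size. Level $k$ contains a light cluster $A_k$, the {\it messenger}, and on its right a heavy cluster $G_k$, the {\it gate}. At time $2^{-k}$ both shrink almost to a point, and afterwards the gate expands rapidly. Left alone, the messenger arrives just in time to pass through the gate. It then overtakes $A_{k-1}$ and slightly delays it, so that $A_{k-1}$ does not pass. Successive messengers thus pass and fail alternately. Since there is no first event, either alternation is possible.
\v
{\bf 1.} We first simplify the equation of motion. Consider a solution given by Theorem~2, with small mass $M$ and initial support in $\{|x|,|v|\leq1/10\}$. For $t\leq1$ all particles lie in an interval of length $<1$. Let $F$ be the mass to the left of a particle, and $\bar x$ the center of mass. Then
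$$\ddot x~=~F-\frac M2-\kappa^2(x-\bar x),\qquad\qquad\ddot{\bar x}~=~0,$$
where $\kappa=0$ on the line and $\kappa=\sqrt M$ on the circle. Introduce the time $s=\kappa^{-1}\tan\kappa t$ (with $s=t$ if $\kappa=0$) and the function $c(s)=(1+\kappa^2s^2)^{-3/2}$. Define $X$ by
\bel{lens}x(t)-\bar x(t)~=~\cos(\kappa t)\,\big[X(s)-\bar X(s)\big],\eeq
where $\bar X''=cM/2$ and $\bar X$ has the same initial position and velocity as $\bar x$. Then $X$ has the same initial position and velocity as $x$. Writing again $t$ for the new time, a direct computation gives
\bel{red}\ddot X~=~c(t)\cdot(\hbox{mass to the left of }X),\qquad\quad0.99\leq c(t)\leq1,\qquad t\in[0,1].\eeq

For two particles we write $\alpha\prec\alpha'$ at a given time if $X_\alpha<X_{\alpha'}$ and $\dot X_\alpha\leq\dot X_{\alpha'}$. By (\ref{red}), the difference $X_{\alpha'}-X_\alpha$ is convex as long as it is positive. Hence {\it once the relation $\alpha\prec\alpha'$ holds, it persists at all later times.}
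\v
{\bf 2.} Let $\ve>0$ be small, with $\ve^{2-p}\,8^{p-1}<1$, and set
\bel{par}V~=~\ve^{-2},\qquad\qquad\tau~=~\frac\ve{100\,V}\,,\qquad\qquad m~=~\frac{3V}\tau\,.\eeq
The constants in the symbols $O(\cdot)$ below are absolute. A further parameter $\eta\in\,]0,\ve^2]$, depending only on $\ve$, will be chosen in step 3.

In the {\it units of level $k$}, mass is measured in multiples of $\ve^k$, time in multiples of $2^{-k}$, and length in multiples of $(\ve/4)^k$. This rescaling preserves the form of (\ref{red}). Unless otherwise stated, formulas concerning level $k$ are written in these units. Let
$$P(t)~=~\int_1^t(t-s)\,c(s)\,ds,$$
so that $\ddot P=c$, $P(1)=\dot P(1)=0$ and $0\leq P\leq(t-1)^2/2$. For $\xi\in[0,1]$ we define the reference curves
\bel{ref}\begin{array}{rl}
x^A(t,\xi)&=~b(t)+10+\xi\big(P(t)+\ve^2\big),\\[2mm]
x^G(t,\xi)&=~x^A(t,1)+V(1-t)-\dfrac\ve{16}+\xi\big(mP(t)+\ve^2\big).\end{array}\eeq
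The base curve $b=b_k$ is the right edge $x^G(\cdot,1)$ of level $k+1$. More precisely, (\ref{ref}) prescribes the width $w_k=x^G(\cdot,1)-b$ of each level, and in the original units we set $b_k=\sum_{j>k}w_j$. This series converges in $\C^2([0,1])$.

The clusters $A_k$ and $G_k$ have masses $1$ and $m$. In each of them the mass is uniformly distributed over the labels $(\xi,\zeta)\in[0,1]\times[-\eta,\eta]$. A particle of $A_k$ starts at $x^A(0,\xi)$ with velocity $\dot x^A(0,\xi)+\zeta$, and similarly for $G_k$. At $t=0$ the clusters occupy disjoint intervals, in the order
$$\cdots~<~A_{k+1}~<~G_{k+1}~<~A_k~<~G_k~<~\cdots$$
Let $f_0$ be the sum of all levels $k\geq k_0$, where $k_0\geq2$ is so large that step 1 applies. Its mass $M=(m+1)\sum_{k\geq k_0}\ve^k$ does not depend on $c$, so the construction is not circular.

Since $P(0)\geq0.49$, the phase space density of each level is at most $2/\eta$ in its own units, and hence at most $(2/\eta)(8/\ve)^k$ in the original ones. Therefore
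\bel{lp}\int f_0^p~\leq~(m+1)\Big(\frac2\eta\Big)^{p-1}\sum_{k\geq k_0}\big(\ve^{2-p}\,8^{p-1}\big)^k~<~\infty.\eeq

For $n\geq k_0$, define $f_0^n$ by removing the levels $k>n$ and spreading their mass uniformly over a fixed square in $\{|x|,|v|\leq1/10\}$, located to the left of and below the support of $f_0$. By step 1, this block stays to the left of all other particles. The functions $f_0^n$ are bounded, have mass $M$, and converge to $f_0$ in $\L^p$. In steps 3--6 we fix $n$ and study the solution $f^n$ provided by Theorem~2. Statements about levels outside the range $k_0\leq k\leq n$ are void.
\v
{\bf 3.} The acceleration of a reference curve is $c$ times the mass initially on its left. Hence the deviation $e_\alpha$ of a particle $\alpha$ from its reference curve satisfies
\bel{dev}e_\alpha(0)=0,\qquad|\dot e_\alpha(0)|\leq\eta,\qquad\ddot e_\alpha~=~c\,(\mu^+_\alpha-\mu^-_\alpha).\eeq
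Here $\mu^+_\alpha(t)$ is the mass which started on the right of $\alpha$ and is on its left at time $t$, while $\mu^-_\alpha(t)$ is the mass which started on its left and is now on its right.

We claim that, if $\eta$ is small enough, {\it for $t\leq3$ the cluster containing $\alpha$ contributes at most $\ve^2$ to $\mu^+_\alpha$ and to $\mu_\alpha^-$.} Consider a cluster, of mass $m_*\in\{1,m\}$. Let $\theta(t)$ be the supremum of $|\xi'-\xi|$ over all pairs of its particles which have met during $[0,t]$. Take two particles with $\xi<\xi'$, and call $z$ their distance. Until they meet, all particles of the cluster with labels in $]\xi+\theta,\,\xi'-\theta[$ lie between them. Thus $\ddot z\geq c\,m_*(\xi'-\xi-2\theta)$, since mass from other clusters can only increase $\ddot z$. Comparing with (\ref{ref}), up to the first meeting we get
$$z(t)~\geq~\ve^2(\xi'-\xi)-6\eta-6m\int_0^t\theta(s)\,ds.$$
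It follows that $\ve^2\theta(t)\leq6\eta+6m\int_0^t\theta\,ds$. By Gronwall's lemma, $\theta(3)\leq6\eta\,\ve^{-2}e^{18m/\ve^2}$. We fix $\eta$ so that this bound is $\leq\ve^2/m$, which proves the claim.
\v
{\bf 4.} Next, we show that the gates do not interfere prematurely with larger levels.
\begin{itemize}
\item[{\bf (S$_k$)}] For $0\leq t\leq1+\tau$, all gates $G_j$ with $j>k$ lie strictly to the left of all particles of the levels $\leq k$.
\end{itemize}
If one of these properties fails, by compactness there is a first instant $t^*$ at which a forbidden contact occurs. The following estimates hold, for every $k$, up to that instant.

By (S$_{k-1}$), for $t\leq2(1+\tau)$ a particle of $G_k$ overtakes only members of its own cluster. By (\ref{dev}),
\bel{up}e_\alpha,~\dot e_\alpha~\leq~O(\ve^2)\qquad\quad\hbox{for }\alpha\in G_k,~~t\leq2(1+\tau).\eeq
By (S$_k$), for $t\leq1+\tau$ a particle of level $k$ is overtaken only by messengers $A_j$, $j\geq k$, and by members of its own cluster. Hence $\mu_\alpha^-\leq2$ and $e_\alpha,\dot e_\alpha\geq-3$. For $t\leq1+\tau$ this gives
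\bel{low}X_\alpha~\geq~b+5\quad\hbox{on }A_k\cup G_k,\qquad\qquad X_\alpha~\geq~b+6+V(1-t)\quad\hbox{on }G_k.\eeq
Let $\gamma_k$ be the particle of $G_k$ with label $(1,0)$. Since $m\dot P(1+\tau)\geq0.99\cdot3V$, we also have
\bel{lead}\dot X_{\gamma_k}(1+\tau)~\geq~\dot b(1+\tau)+V.\eeq

On the other hand, (\ref{up}) at level $k+1$ shows that the particles of $G_{k+1}$ satisfy $X\leq b+1$ for $t\leq1+\tau$. They also satisfy $\dot X\leq\dot b+1$ at $t=1+\tau$, because their reference velocities are then increasing in $\xi$. Hence $G_{k+1}\prec\gamma_k$ at $t=1+\tau$, and ever after.

A gate $G_j$ with $j\geq k+2$ never gets past $\gamma_{k+1}$. Indeed, until the time $1+\tau$ of level $k+1$ this follows from (S$_{k+1}$), and afterwards from $G_j\prec\gamma_{j-1}\prec\cdots\prec\gamma_{k+1}$. Thus, for $t\leq1+\tau$, all gates $G_j$ with $j>k$ lie in $\{X\leq b+1\}$. Level $k$ lies in $\{X\geq b+5\}$ by (\ref{low}), and so do the levels $<k$, by (S$_{k-1}$). No forbidden contact can therefore occur at $t^*$.

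This proves (S$_k$) and (\ref{up})--(\ref{lead}) for all $k$. It also shows that {\it the gates $G_j$, $j>k$, remain to the left of $\gamma_k$ at all times.}
\v
{\bf 5.} Let $s_k$ be the first time at which $A_k$ touches $G_k$, or $s_k=1+\tau$ if there is no earlier contact. Up to this time, particles of $A_k$ overtake only members of their own cluster. Hence
\bel{upA}e_\alpha,~\dot e_\alpha~\leq~O(\ve^2)\qquad\quad\hbox{for }\alpha\in A_k,~~t\leq s_k.\eeq
For $\alpha\in G_k$ and $t\leq s_k$ we have $\mu^-_\alpha\leq\ve+O(\ve^2)$, and so $e_\alpha\geq-\ve$. The gap between the two clusters is thus at least $V(1-t)-\ve/16-\ve-O(\ve^2)$. It follows that
\bel{sk}s_k~\geq~t_1~\doteq~1-2\ve/V~=~1-200\tau.\eeq

We now bound the speed of a messenger. For $\alpha\in A_k$ set $z=X_\alpha-x^G(\cdot,1)$. By (\ref{upA}), we have $z\leq0$ on $[0,t_1]$, and $\dot z(t_1)\leq V+200(m+1)\tau+O(\ve^2)=O(V)$. As long as $\alpha$ has not met $G_{k-1}$, the only mass from the levels $<k$ that it can overtake is that of $A_{k-1}$. So $\ddot z\leq1/\ve$, and $z\leq O(V)$ for $t\leq2(1+\tau)$.

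Shift the index by one and pass to the units of level $k$. We have shown that the particles of $A_{k+1}$ satisfy $X\leq b+O(\ve V)$ until they meet $G_k$. By (\ref{low}), this cannot happen before the time $1-O(\ve)$. For $\alpha\in G_k$ and $t\leq s_k$, we thus have $\mu_\alpha^-=O(\ve^2)$, except during a final interval of length $O(\ve)$, where $\mu^-_\alpha\leq2\ve$. Therefore
\bel{lowG}e_\alpha~\geq~-O(\ve^2)\qquad\quad\hbox{for }\alpha\in G_k,~~t\leq s_k.\eeq
\v
{\bf 6.} We say that $A_k$ {\it is stopped} if all its particles remain to the left of $\gamma_k$ at all times. We say that $A_k$ {\it passes} if all its particles satisfy
\bel{pass}X_\alpha(t)~\geq~x^G(t,1)+\frac V2(t-1)\qquad\quad\hbox{for }1\leq t\leq3.\eeq

{\it If $A_{k+1}$ is stopped, or if $k=n$, then $A_k$ passes.} Indeed, by (S$_k$), in this case $A_{k+1}$ does not reach level $k$ for $t\leq1$. For $\alpha\in A_k$ we thus have $\mu^-_\alpha=O(\ve^2)$, and
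$$X_\alpha(1)~\geq~b(1)+10-O(\ve^2),\qquad\qquad\dot X_\alpha(1)~\geq~\dot b(1)-O(\ve^2).$$
By (\ref{up}), at $t=1$ the particles of $G_k$ satisfy $X\leq b+10-\ve/16+O(\ve^2)$ and $\dot X\leq\dot b-V+O(\ve^2)$. Hence $G_k\prec\alpha$ for $t\geq1$. From then on, the block and all gates $G_j$, $j\geq k$, lie to the left of $\alpha$, while the messengers $A_j$, $j\geq k$, have total mass $\leq2$. The function $z=X_\alpha-x^G(\cdot,1)$ thus satisfies $z(1)\geq0$, $\dot z(1)\geq V-1$ and $\ddot z\geq-2$. This yields (\ref{pass}).

{\it If $A_{k+1}$ passes, then $A_k$ is stopped.} Indeed, in the units of level $k$, (\ref{pass}) states that the particles of $A_{k+1}$ satisfy
$$X~\geq~b+\frac{\ve V}4\Big(t-\frac12\Big)\qquad\quad\hbox{for }\frac12\leq t\leq\frac32\,.$$
By (\ref{upA}), those of $A_k$ satisfy $X\leq b+11$ for $t\leq s_k$. Hence $\mu^-_\alpha\geq\ve$ for all $\alpha\in A_k$ and $\frac12+44\ve<t\leq s_k$. From (\ref{dev}) and (\ref{sk}) we obtain
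$$e_\alpha(s_k)~\leq~O(\ve^2)-\frac{0.99\,\ve}2\Big(\frac12-O(\ve)\Big)^2~\leq~-\frac\ve9\,.$$
Together with (\ref{lowG}), this shows that at time $s_k$ the gap between $A_k$ and $G_k$ is at least
$$-V\tau-\frac\ve{16}+\frac\ve9-O(\ve^2)~=~\Big(\frac19-\frac1{16}-\frac1{100}\Big)\ve-O(\ve^2)~>~0.$$
So $s_k=1+\tau$, and no contact has occurred. At this time $\dot X_\alpha\leq\dot b+1$ on $A_k$, by (\ref{upA}). Recalling (\ref{lead}), we conclude that $A_k\prec\gamma_k$.
\v
{\bf 7.} By downward induction, $A_{k_0}$ passes if $n-k_0$ is even and is stopped if $n-k_0$ is odd. Consider the time $t=2$, in the units of level $k_0$. By (\ref{pass}), (\ref{up}) and the last statement of step 4,
\bel{dist}\begin{array}{ll}
n-k_0\hbox{ even:}\quad&\hbox{the mass in }\{X\geq x^G(2,1)+V/2\}\hbox{ is at least }1,\\[1mm]
n-k_0\hbox{ odd:}&\hbox{the mass in }\{X>x^G(2,1)+1\}\hbox{ is at most }2\ve.\end{array}\eeq

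We now return to the original variables. On bounded time intervals the solutions $f^n$ are supported in a fixed compact set. They satisfy $\|f^n(t)\|_{\L^p}=\|f_0^n\|_{\L^p}$, and by (\ref{weak}) they are weakly equicontinuous in time. Along a subsequence of either parity we thus have $f^n(t)\rightharpoonup f(t)$ in $\L^p$, for every $t\geq0$.

The fields $E^n(t,\cdot)$ converge pointwise to the field of $f(t)$. They are equicontinuous by the $\L^p$ bound, so the convergence is locally uniform in $x$. We can therefore pass to the limit in (\ref{weak}). Both limits are weak solutions with initial data $f_0$, and satisfy $\|f(t)\|_{\L^p}\leq\|f_0\|_{\L^p}$.

The transformation (\ref{lens}) depends on $n$ only through the initial position and velocity of the center of mass, which converge. Hence the bounds (\ref{dist}) pass to the limit, and the two solutions are distinct.\endproof

\section{Proof of Corollary 1}

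{\bf 1.} If $f$ is a plane symmetric solution, then $g=\int f\,dv'$ solves (\ref{vp}) on $\T\times\R$, and $-\nabla\phi=(E,0,\ldots,0)$. Let $D=3$. For every $R>0$ one has
$$g_0~\leq~\pi R^2\|f_0\|_{\L^\infty}+R^{-2}\int|v'|^2f_0\,dv'.$$
Optimizing in $R$ gives $g_0^2\leq4\pi\|f_0\|_{\L^\infty}\int|v'|^2f_0\,dv'$, so that $g_0\in\L^1\cap\L^2$. By Theorem~2, the field $E$ and its characteristics are uniquely determined.

For every nonnegative $\chi\in\C_c^1(\R^2)$, the measure $\int\chi(v')f\,dv'$ solves the linear equation (\ref{weak}) with this field. By Theorem~1 it is transported by $\Phi_t$. Hence $f(t,x_1,v_1,v')=f_0(\Phi_t^{-1}(x_1,v_1),v')$. Conversely, this formula defines a solution. This proves (i).
\v
{\bf 2.} To prove (ii), set $p=1+s/(D-1)\in\,]1,2[\,$, and let $g^n$ be the solutions constructed in Section~5 on the circle. Calling $c_D$ the volume of the unit ball in $\R^{D-1}$, define
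$$f^n(t,x,v)~\doteq~{\bf 1}_{\{c_D|v'|^{D-1}\,<\,g^n(t,x_1,v_1)\}}\,.$$
Then $\int f^n\,dv'=g^n$. Since $g^n$ is constant along characteristics, $f^n$ solves (\ref{vpd}). The initial data converge in $\L^1$, because the functions $g^n(0)$ do.

The integral $\iint|v'|^sf^n\,dx\,dv$ is a constant multiple of $\|g^n(t)\|_{\L^p}^p$, and $v_1$ stays bounded on bounded time intervals. Hence no mass escapes to infinity. Taking weak-$*$ limits along the two subsequences, as in step 7 of Section~5, we obtain two solutions with the same initial data and the required bounds. They are distinct, because their marginals are the two solutions of Theorem~3.\endproof

\begin{thebibliography}{99}
\bibitem{ACF} L.~Ambrosio, M.~Colombo, and A.~Figalli, On the Lagrangian structure of transport equations: the Vlasov-Poisson system, {\it Duke Math. J.} {\bf 166} (2017), 3505--3568.

\bibitem{AC} L.~Ambrosio and G.~Crippa, Continuity equations and ODE flows with non-smooth velocity, {\it Proc. Roy. Soc. Edinburgh Sect. A} {\bf 144} (2014), 1191--1244.

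\bibitem{Bo} M.~Bostan, Existence and uniqueness of the mild solution for the 1D Vlasov-Poisson initial-boundary value problem, {\it SIAM J. Math. Anal.} {\bf 37} (2005), 156--188.

\bibitem{Bou} F.~Bouchut, Renormalized solutions to the Vlasov equation with coefficients of bounded variation, {\it Arch. Rational Mech. Anal.} {\bf 157} (2001), 75--90.

\bibitem{Br} A.~Bressan, Unique solutions for a class of discontinuous differential equations, {\it Proc. Amer. Math. Soc.} {\bf 104} (1988), 772--778.

\bibitem{BCZ} A.~Bressan, G.~Chen, and Q.~Zhang, Uniqueness of conservative solutions to the Camassa-Holm equation via characteristics, {\it Discrete Contin. Dyn. Syst.} {\bf 35} (2015), 25--42.

\bibitem{CISS} G.~Crippa, M.~Inversi, C.~Saffirio, and G.~Stefani, Existence and stability of weak solutions of the Vlasov-Poisson system in localised Yudovich spaces, {\it Nonlinearity} {\bf 37} (2024).

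\bibitem{Ha} M.~Hauray, Mean field limit for the one dimensional Vlasov-Poisson equation, {\it S\'eminaire Laurent Schwartz, EDP et applications} (2012--2013), Exp.~21.

\bibitem{HJ} M.~Hauray and P.-E.~Jabin, Particle approximation of Vlasov equations with singular forces: propagation of chaos, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 48} (2015), 891--940.

\bibitem{Ia} M.~Iacobelli, A new perspective on Wasserstein distances for kinetic problems, {\it Arch. Rational Mech. Anal.} {\bf 244} (2022), 27--50.

\bibitem{Io} S.~V.~Iordanskii, The Cauchy problem for the kinetic equation of plasma, {\it Trudy Mat. Inst. Steklov} {\bf 60} (1961), 181--194.

\bibitem{LP} D.~Lazarovici and P.~Pickl, A mean field limit for the Vlasov-Poisson system, {\it Arch. Rational Mech. Anal.} {\bf 225} (2017), 1201--1231.

\bibitem{Lo} G.~Loeper, Uniqueness of the solution to the Vlasov-Poisson system with bounded density, {\it J. Math. Pures Appl.} {\bf 86} (2006), 68--79.

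\bibitem{MMZ} A.~Majda, G.~Majda, and Y.~Zheng, Concentrations in the one-dimensional Vlasov-Poisson equations, I: Temporal development and non-unique weak solutions in the single component case, {\it Physica D} {\bf 74} (1994), 268--300.

\bibitem{Mi} E.~Miot, A uniqueness criterion for unbounded solutions to the Vlasov-Poisson system, {\it Comm. Math. Phys.} {\bf 346} (2016), 469--482.

\bibitem{Pf} K.~Pfaffelmoser, Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data, {\it J. Differential Equations} {\bf 95} (1992), 281--303.

\bibitem{Sc} M.~Schatzman, A class of nonlinear differential equations of second order in time, {\it Nonlinear Anal.} {\bf 2} (1978), 355--373.

\bibitem{ZM} Y.~Zheng and A.~Majda, Existence of global weak solutions to one-component Vlasov-Poisson and Fokker-Planck-Poisson systems in one space dimension with measures as initial data, {\it Comm. Pure Appl. Math.} {\bf 47} (1994), 1365--1401.
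\end{thebibliography}

\end{document}
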